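\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\XX}{\mathsf{X}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\mass}{\mathsf{m}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\heat}{\mathrm{h}}
\newcommand{\hodge}[1]{\mathrm{h}_{\mathrm{H},#1}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\HS}{\mathrm{H}^{1,2}(\XX)}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Hb}{\mathsf{H}_{\mathrm{b}}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Rc}{\mathcal{R}}
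\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\supp}{supp}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\begin{document}
\title{The converse of Rademacher's theorem on RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the De Philippis--Rindler converse of Rademacher's theorem on every $\RCD(K,\infty)$ space whose tangent module has finite dimension $n$, hence on every $\RCD(K,N)$ space. No nonzero measure carries $n+1$ independent metric $1$-currents, and a measure carries $n$ of them exactly when it is absolutely continuous with respect to the $n$-dimensional part of the reference measure. The proof is based on the heat flow of vector fields and uses no charts, blow-ups or doubling property.
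\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A singular measure on $\RR^n$ cannot be decomposed into curves in $n$ independent ways. More precisely, De Philippis and Rindler proved in \cite{DR16} that if $n$ normal $1$-currents in $\RR^n$ are linearly independent $\nu$-almost everywhere, then $\nu\ll\mathcal L^n$. This one statement is behind much of the first order theory of singular measures. It implies Alberti's rank one theorem for BV functions \cite{Alb93} and the flat chain conjecture of \cite{AK00} in top dimension. Together with \cite{AM16}, it shows that Rademacher's theorem holds only for absolutely continuous measures, and it settles Cheeger's conjecture on the image of the measure under a chart \cite{Che99,DMR17}.

It is natural to ask for the same statement on spaces with Ricci curvature bounded from below. The difficulty is that the measure to be excluded lives on a negligible set. The rectifiability of $\RCD(K,N)$ spaces \cite{MN19} and the constancy of their dimension \cite{BS20} give no information there, and negligible sets can be large: the singular set of a Ricci limit space may have greater Hausdorff dimension than the regular one \cite{PW22}. For functions of bounded variation this problem is solved by the capacity. Brena and Gigli \cite{BG22}, building on \cite{BPS23}, develop their calculus from the fact that total variations do not charge sets of zero capacity, and the rank one theorem was then proved on $\RCD(K,N)$ spaces in \cite{ABP24} by means of sets of finite perimeter. A general $1$-current is out of reach of these tools, as already a segment in $\RR^3$ has zero capacity.

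\bigskip

In this paper we prove the theorem for an arbitrary $\RCD(K,\infty)$ space $(\XX,\dist,\mass)$ whose tangent module has finite dimension $n$. Let $\XX_n$ be the set on which the dimension equals $n$. On an $\RCD(K,N)$ space, $n$ is the essential dimension and $\XX_n$ has full measure. Our main result, Theorem \ref{main}, is that no nonzero finite Borel measure $\nu$ carries $n+1$ independent metric $1$-currents, and that
\begin{equation}\label{intro}
\nu\text{ carries $n$ independent metric $1$-currents}\quad\Longleftrightarrow\quad\nu\ll\mass\mres\XX_n.
\end{equation}
The left hand side (see Definition \ref{indep}) depends only on the bi-Lipschitz class of the distance. We draw three consequences.
\begin{enumerate}[label=\roman*)]
\item A measure for which Lipschitz functions are differentiable almost everywhere with respect to an $n$-dimensional chart is absolutely continuous (Corollary \ref{rad}).
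\item Metric $n$-currents have absolutely continuous mass, and metric currents of higher dimension vanish (Corollary \ref{curr}).
\item Negligible sets are purely $n$-unrectifiable, and the class of $\mass\mres\XX_n$ is preserved by bi-Lipschitz homeomorphisms (Corollary \ref{bilip}).
\end{enumerate}

To our knowledge \eqref{intro} is new also for $\RCD(K,N)$ spaces. The closest earlier results on these spaces concern reference measures only. In \cite{DMR17,KM18,GP21} the Euclidean theorem is applied in charts to show that $\mass$ is absolutely continuous with respect to a Hausdorff measure. Kell \cite{Kel17} proved by optimal transport that two measures which satisfy $\RCD(K,N)$ with $N<\infty$ for the same distance are mutually absolutely continuous.

\bigskip

The proof in \cite{DR16} combines a blow-up with Fourier multipliers, and neither is at our disposal. Instead, we show that a normal $1$-current can be taken as initial datum for the heat flow of vector fields. Given $n$ currents, dominated together with their boundaries by a measure $\mu$, we obtain vector fields $V^1_t,\dots,V^n_t$ that are dominated, together with their divergences, by the density $\rho_t=\heat_t\mu$. The Bochner formula bounds the covariant derivatives of $V^i_t/(1+\rho_t)$ in $\Lp^2(\rho_t\,\mass\otimes\mathrm{d}t)$, down to $t=0$. Where these fields form a basis, the bound on the divergences turns this into a bound on $\nabla\log(1+\rho_t)$. This prevents $\rho_t$ from concentrating there as $t\searrow0$ (Proposition \ref{key}).

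In the Euclidean space, the heat flow was used as a substitute for Fourier analysis by Gennaioli and Rindler \cite{GR26}, who obtained a new proof of the main theorem of \cite{DR16}. Another proof, by a nonlinear test integrand, is in \cite{AA26}. The use of the heat flow of vector fields to study distributional derivatives on $\RCD$ spaces comes from \cite{BPS23,BG22}.

Some questions remain outside the scope of this paper. Our result concerns measures: we do not construct Lipschitz functions that fail to be differentiable at every point of a given negligible set. Also, the argument relies on the linearity of the heat flow, so it says nothing about $\mathrm{CD}(K,N)$ spaces that are not infinitesimally Hilbertian. On the other hand, a finiteness assumption on the dimension is unavoidable, see Remark \ref{gauss}.

\section{Preliminaries}
\subsection{RCD spaces and heat flow}
Throughout the paper $(\XX,\dist,\mass)$ is an $\RCD(K,\infty)$ space and $\kappa:=\max\{-K,0\}$. In particular $(\XX,\dist)$ is a complete and separable length space, which we assume not to be a point, and $\mass$ has full support and is finite on bounded sets. We refer to \cite{AGS14,AGMR15} for the basic theory.

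Let $p_t(x,y)$ be the heat kernel. The probability measures $p_t(x,\cdot)\mass$ converge narrowly to $\delta_x$ as $t\searrow0$. For $f$ bounded and Borel, $\heat_tf(x):=\int f\,p_t(x,\cdot)\dd\mass$ is defined at every point and is Lipschitz. For a finite signed measure $\sigma$ we denote by $\heat_t\sigma$ the \emph{function} in $\Lp^1(\mass)$ characterized by
\[
\int f\,\heat_t\sigma\dd\mass=\int\heat_tf\dd\sigma\qquad\text{for every bounded Borel }f.
\]
By \cite[Corollary 4.3]{Sav14}, if $f\in\HS$ is bounded and Lipschitz then
\begin{equation}\label{BE}
\lip(\heat_tf)\le e^{\kappa t}\heat_t|\nabla f|\qquad\text{everywhere on }\XX,
\end{equation}
where $\lip$ is the pointwise Lipschitz constant. The dimension free Harnack inequality \cite[Theorem 3.1]{Li16} gives $(\heat_tf(x))^2\le\heat_t(f^2)(y)\exp(C_{K,t}\,\dist^2(x,y))$. Averaging in $y$ over a fixed ball, we see that $|\heat_tf|\le C\|f\|_{\Lp^2}$ on any given bounded set. By duality,
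\begin{equation}\label{L2}
\heat_t\sigma\in\Lp^1(\mass)\cap\Lp^2(\mass)\qquad\text{if $\sigma$ has bounded support.}
\end{equation}

We work with the following vector space of test functions:
\[
\TT:=\{\psi\in D(\Delta):\ \psi\text{ and }\Delta\psi\text{ are bounded, Lipschitz and in }\HS\}.
\]
It is invariant under $\heat_t$. If $f$ is Lipschitz with bounded support and $\eta\in C_c^\infty((1,2))$ has integral $1$, then the functions $\int\heat_{\epsilon r}f\,\eta(r)\dd r$ belong to $\TT$. As $\epsilon\searrow0$ they converge to $f$ pointwise and in $\HS$, with bounded Lipschitz constants. In particular $\TT$ is dense in $\HS$.

\subsection{Calculus of vector fields}
We use the language of \cite{Gig18}. The tangent module $\Lp^2(T\XX)$ induces a Borel partition of $\XX$ into the sets $\XX_k$, $k\in\NN\cup\{\infty\}$, on which it has dimension $k$. We set
\[
\dim\XX:=\sup\{k:\mass(\XX_k)>0\}.
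\]
On $\XX_k$, $k<\infty$, there is a measurable orthonormal frame with $k$ elements, so linear algebra can be applied pointwise. For $\RCD(K,N)$ spaces with $N<\infty$, $\dim\XX$ is the essential dimension $n$ and $\mass(\XX\setminus\XX_n)=0$, by \cite{BS20,GP22}. We will not need the dimension to be constant.

Let $\HH:=\mathrm{H}^{1,2}_{\mathrm H}(T\XX)$ be the domain of the Hodge energy
\[
\EE(X,Y):=\int\mathrm{d}X\cdot\mathrm{d}Y+\dive X\dive Y\dd\mass,
\]
and let $\hodge t=e^{-t\Delta_{\mathrm H}}$ be the associated self-adjoint semigroup on $\Lp^2(T\XX)$. We have $\hodge t\nabla f=\nabla\heat_tf$ for $f\in\HS$ and, by the Hess--Schrader--Uhlenbrock inequality proved in \cite{Bra22},
\begin{equation}\label{HSU}
|\hodge tX|\le e^{\kappa t}\heat_t|X|\quad\mass\text{-a.e.}\qquad\text{for every }X\in\Lp^2(T\XX).
\end{equation}

Elements of $\HH$ have a covariant derivative in $\Lp^2$. Let $\Hb$ be the space of bounded elements of $\HH$; it contains $\nabla\psi$ for $\psi\in\TT$. Let $\Alg:=\RR+\HS\cap\Lp^\infty(\mass)$. If $f\in\Alg$ and $X,Y\in\Hb$, then $fX\in\Hb$ and $X\cdot Y\in\HS\cap\Lp^\infty(\mass)$, with
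\begin{equation}\label{leib}
\begin{gathered}
\nabla(fX)=\nabla f\otimes X+f\nabla X,\qquad\dive(fX)=\nabla f\cdot X+f\dive X,\\
Z\cdot\nabla(X\cdot Y)=\nabla X:(Z\otimes Y)+\nabla Y:(Z\otimes X)\quad\text{for every vector field }Z.
\end{gathered}
\end{equation}
See \cite[Lemmas 3.3 and 3.4]{BG22}, \cite[Section 3.4]{Gig18} and \cite{DGP21}.

The Ricci tensor enters through the continuous symmetric bilinear form on $\HH$ given by
\[
\Rc(X,Y):=\EE(X,Y)-\int\nabla X:\nabla Y\dd\mass+\kappa\int X\cdot Y\dd\mass.
\]
This is the total mass of the measure $\mathbf{Ric}(X,Y)+\kappa X\cdot Y\,\mass$ of \cite[Section 3.6]{Gig18}. It is proved there that $\mathbf{Ric}(X,X)\ge K|X|^2\mass$, and that $\mathbf{Ric}(fX,Y)=f\,\mathbf{Ric}(X,Y)$ for test functions $f$. Therefore
\begin{equation}\label{ric}
\Rc(X,X)\ge0,\qquad\Rc(fX,Y)=\Rc(X,fY)\qquad\text{for }X,Y\in\Hb,\ f\in\Alg.
\end{equation}
Indeed, any $f\in\HS\cap\Lp^\infty(\mass)$ is the limit in $\HS$ of equibounded test functions $f_l$, and then $f_lX\to fX$ in $\HH$ for $X\in\Hb$ (see the proof of \cite[Lemma 3.3]{BG22}).

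If $f\in\Alg$ is non negative, writing $f+\epsilon$ as a square in \eqref{ric} gives $\Rc(fX,X)\ge0$. Next, let $f,u\in\Alg$ with $u\ge1$. Then $\Rc(fX,uY)=\Rc(f\sqrt uX,\sqrt uY)$ and $\Rc(uf^2X,X)\le\|f\|^2_{\Lp^\infty}\Rc(uX,X)$. The Cauchy--Schwarz inequality for $\Rc$ now yields
\begin{equation}\label{CS}
|\Rc(fX,uY)|\le\|f\|_{\Lp^\infty}\,\Rc(uX,X)^{1/2}\,\Rc(uY,Y)^{1/2}.
\end{equation}

\subsection{Metric currents}
Currents are understood in the sense of \cite{AK00} and have finite mass. Thus a $1$-current is a bilinear functional $T(g,f)$, defined for $g$ bounded Borel and $f$ Lipschitz. It is local, it is continuous under pointwise convergence of $f$ with bounded Lipschitz constants, and it satisfies $|T(g,f)|\le\Lip(f)\int|g|\dd\|T\|$, where the finite measure $\|T\|$ is its mass. By locality, and since $\XX$ is a length space,
\begin{equation}\label{loc}
|T(g,f)|\le\int|g|\,G\dd\|T\|\qquad\text{if $G$ is bounded and continuous and }\lip f\le G.
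\end{equation}
We write $(T\mres a)(g,f):=T(ag,f)$. The current is \emph{normal} if there is a finite signed measure $\partial T$ with $T(1,f)=\int f\dd\partial T$ for bounded Lipschitz $f$. If $\mu$ is a finite measure with $\|T\|\ll\mu$, we define $Tf\in\Lp^1(\mu)$ by $T(g,f)=\int g\,Tf\dd\mu$.

\begin{thm}[{\cite[Theorem 1.3]{BCTVW25}}]\label{approx}
On a complete, separable and quasiconvex metric space, every $1$-current is a limit in mass of normal $1$-currents.
\end{thm}
Multiplying by Lipschitz cut-off functions, we can take the approximating currents with bounded support.

\begin{defn}\label{indep}
A finite Borel measure $\nu$ \emph{carries $k$ independent $1$-currents} if there are $1$-currents $T_1,\dots,T_k$ such that, for bounded Borel functions $a_1,\dots,a_k$,
\[
\sum_{i=1}^kT_i\mres a_i=0\quad\Longrightarrow\quad a_1=\dots=a_k=0\quad\nu\text{-a.e.}
\]
\end{defn}
This property passes to finite measures that are absolutely continuous with respect to $\nu$. It holds if $\nu$ is concentrated on a union of disjoint Borel sets $B_l$, $l\in\NN$, such that each $\nu\mres B_l$ carries $k$ independent currents $T^l_i$: one takes $T_i:=\sum_lc_lT_i^l\mres B_l$ with $c_l>0$ small enough.

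Finally, given $1$-currents $T=(T_1,\dots,T_k)$ and Lipschitz functions $\psi=(\psi_1,\dots,\psi_k)$, we define the finite measure
\[
\Det(T,\psi):=\big|\det(T_i\psi_j)_{i,j}\big|^{1/k}\,\mu,
\]
where $\mu$ is any finite measure with $\|T_i\|\ll\mu$ for all $i$. By homogeneity it does not depend on $\mu$.

\section{The theory in arbitrary dimension}
No assumption on $\dim\XX$ is made in this section. We fix a finite Borel measure $\mu$ with bounded support and set, for $t\in(0,1]$,
\[
\rho_t:=\heat_t\mu,\qquad\mathrm{d}\pi_t(x,y):=p_t(x,y)\dd\mu(x)\dd\mass(y).
\]
The marginals of $\pi_t$ are $\mu$ and $\rho_t\mass$, and $\rho_t\in\Lp^2(\mass)$ by \eqref{L2}. By dominated convergence,
\begin{equation}\label{diag}
\lim_{t\searrow0}\int|g(y)-g(x)|\dd\pi_t(x,y)=0\qquad\text{for every }g\in C_{\mathrm b}(\XX).
\end{equation}

\subsection{The heat flow of a normal current}
Vector fields on $\XX$ need not have traces on the set where a current lives, so we cannot define the heat flow of a current by duality. We construct it instead by cutting the current into small pieces and testing each piece against gradients only.

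\begin{prop}\label{flow}
Let $T$ be a normal $1$-current with $\|T\|+|\partial T|\le\mu$. Then there are $V_t\in\Lp^2(T\XX)$, $t\in(0,1]$, such that
\begin{equation}\label{flow1}
V_t=\hodge{t-s}V_s\quad\text{for }s<t,\qquad|V_t|\le e^{\kappa t}\rho_t,\qquad|\dive V_t|\le\rho_t,
\end{equation}
and such that, for every bounded Lipschitz $g$ and every $\psi\in\TT$,
\begin{equation}\label{flow2}
\lim_{t\searrow0}\int g\,V_t\cdot\nabla\psi\dd\mass=T(g,\psi).
\end{equation}
\end{prop}
\begin{proof}
\textsc{Step 1}. We construct approximate solutions. Fix $s\in(0,1)$, a countable Borel partition $\{B_l\}_l$ of $\XX$ into non empty sets of diameter at most $s$, and points $x_l\in B_l$. Put $\rho^l_t:=\heat_t(\mu\mres B_l)$, so that $\sum_l\rho_t^l=\rho_t$. By \eqref{BE} and \eqref{loc},
\[
|T(\one_{B_l},\heat_s\psi)|\le e^{\kappa s}\int_{B_l}\heat_s|\nabla\psi|\dd\mu=e^{\kappa s}\int|\nabla\psi|\,\rho^l_s\dd\mass\qquad\text{for every }\psi\in\TT.
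\]
The seminorm $Z\mapsto e^{\kappa s}\int|Z|\rho^l_s\dd\mass$ is continuous on $\Lp^2(T\XX)$. The theorems of Hahn--Banach and Riesz then give $W_l\in\Lp^2(T\XX)$ with $|W_l|\le e^{\kappa s}\rho_s^l$ and $\int W_l\cdot\nabla\psi\dd\mass=T(\one_{B_l},\heat_s\psi)$ for every $\psi\in\TT$. For $t\ge s$ set
\[
V^{s,l}_t:=\hodge{t-s}W_l,\qquad V^s_t:=\sum_lV^{s,l}_t.
\]
By \eqref{HSU}, self-adjointness and commutation with gradients,
\begin{equation}\label{pieces}
|V^{s,l}_t|\le e^{\kappa t}\rho^l_t,\qquad\int V^{s,l}_t\cdot\nabla\psi\dd\mass=T(\one_{B_l},\heat_t\psi).
\end{equation}
In particular the series converges in $\Lp^2(T\XX)$ and $|V^s_t|\le e^{\kappa t}\rho_t$. Multiply the identity in \eqref{pieces} by $g(x_l)$ and sum over $l$. Replacing $g(x_l)$ with $g$ on both sides, we obtain
\begin{align*}
\Big|\int g\,V^s_t\cdot\nabla\psi\dd\mass-T(g,\heat_t\psi)\Big|
&\le e^\kappa\Lip(\psi)\sum_l\Big(\int|g-g(x_l)|\rho^l_t\dd\mass+\int_{B_l}|g-g(x_l)|\dd\mu\Big)\\
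&\le e^\kappa\Lip(\psi)\Big(\int|g(y)-g(x)|\dd\pi_t+2s\Lip(g)\mu(\XX)\Big).
\end{align*}

\textsc{Step 2}. We let $s\searrow0$. Choose a sequence of values of $s$ along which $V^s_{1/j}$ converges weakly in $\Lp^2(T\XX)$ for every integer $j\ge1$. By the semigroup property, $V^s_t$ converges weakly along this sequence for every $t\in(0,1]$. The limits $V_t$ satisfy the first two properties in \eqref{flow1}, and
\begin{equation}\label{almost}
\Big|\int g\,V_t\cdot\nabla\psi\dd\mass-T(g,\heat_t\psi)\Big|\le e^\kappa\Lip(\psi)\int|g(y)-g(x)|\dd\pi_t.
\end{equation}
For $g=1$ this says that $\int V_t\cdot\nabla\psi\dd\mass=\int\psi\,\heat_t(\partial T)\dd\mass$ for every $\psi\in\TT$. Hence $\dive V_t=-\heat_t(\partial T)$, which gives the third property. Finally, \eqref{flow2} follows from \eqref{almost}, \eqref{diag} and the continuity of $T$.
\end{proof}

\subsection{Behaviour for small times}
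Linear independence is not preserved by weak convergence, so \eqref{flow2} is not enough for our purposes. We show that norms converge in a stronger sense.

\begin{defn}
Let $f_t\in\Lp^\infty(\mass)$, $t\in(0,1]$, be equibounded and let $f\in\Lp^\infty(\mu)$. We write $f_t\rightsquigarrow f$ if
\[
\lim_{t\searrow0}\int|f_t(y)-f(x)|\dd\pi_t(x,y)=0.
\]
\end{defn}
This convergence is preserved when a continuous function is applied to finitely many families. It implies that $f_t\rho_t\mass\to f\mu$ narrowly. Moreover, with the convention $0/0=0$,
\begin{equation}\label{ratio}
\heat_t(f\mu)/\rho_t\rightsquigarrow f\qquad\text{for every }f\in\Lp^\infty(\mu).
\end{equation}
Indeed, for $f\in C_{\mathrm b}(\XX)$ this follows from \eqref{diag} and the bound $\|\heat_t(f\mu)-f\rho_t\|_{\Lp^1}\le\int|f(x)-f(y)|\dd\pi_t$. The general case follows by density, since the integral to be estimated is a $2$-Lipschitz function of $f\in\Lp^1(\mu)$.

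\begin{lem}\label{norms}
Let $\psi\in\TT$, and let $V_t\in\Lp^2(T\XX)$, $t\in(0,1]$, satisfy $V_t=\hodge{t-s}V_s$ for $s<t$ and $|V_t|\le\Lambda\rho_t$ for some constant $\Lambda$. Then there are $g,f\in\Lp^\infty(\mu)$ such that $|\nabla\psi|\rightsquigarrow g$ and $|V_t|/\rho_t\rightsquigarrow f$.
\end{lem}
\begin{proof}
\textsc{Step 1}. We consider $|\nabla\psi|$. Since $\psi=\heat_s\psi-\int_0^s\heat_r\Delta\psi\dd r$ and both $\psi$ and $\Delta\psi$ are Lipschitz, \eqref{BE} gives a constant $C$ such that
\[
|\nabla\psi|\le g_s:=\heat_s|\nabla\psi|+Cs\quad\mass\text{-a.e.}\qquad\text{for }s\in(0,1].
\]
Applying $\heat_t$ we get $g_t\le g_{t+s}$ everywhere. So the bounded continuous functions $g_s$ decrease, as $s\searrow0$, to a function $g$. For $t\le s$ we have
\[
\int(g_s-|\nabla\psi|)\rho_t\dd\mass=\int(g_{t+s}-g_t)\dd\mu\le\int(g_{2s}-g)\dd\mu.
\]
Using the triangle inequality and \eqref{diag} for $g_s$, we deduce that
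\[
\limsup_{t\searrow0}\int\big||\nabla\psi|(y)-g(x)\big|\dd\pi_t\le2\int(g_{2s}-g)\dd\mu.
\]
The right hand side tends to $0$ as $s\searrow0$.

\textsc{Step 2}. We consider $V_t$. Put $\sigma_t:=e^{-\kappa t}|V_t|\le\Lambda\rho_t$. By \eqref{HSU}, $\sigma_{t+s}\le\heat_t\sigma_s$, so $\|\sigma_t\|_{\Lp^1}$ is non increasing in $t$. Since $\rho_s\mass\to\mu$ narrowly, Prokhorov's theorem gives $s_l\searrow0$ such that $\sigma_{s_l}\mass$ converges narrowly. The limit has the form $f\mu$ with $0\le f\le\Lambda$. For $\phi\ge0$ Lipschitz with bounded support and $t<1$,
\[
\int\phi\,\sigma_t\dd\mass=\lim_l\int\phi\,\sigma_{t+s_l}\dd\mass\le\lim_l\int\heat_t\phi\ \sigma_{s_l}\dd\mass=\int\phi\,\heat_t(f\mu)\dd\mass.
\]
Thus $\sigma_t\le\heat_t(f\mu)$. By monotonicity, $\|\sigma_t\|_{\Lp^1}\to\int f\dd\mu$ as $t\searrow0$. It follows that $\|\heat_t(f\mu)-\sigma_t\|_{\Lp^1}\to0$, and we conclude by \eqref{ratio}.
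\end{proof}

\begin{prop}\label{gram}
Let $T_1,\dots,T_k$ be normal $1$-currents with $\|T_i\|+|\partial T_i|\le\mu$, let $V^i_t$ be the vector fields given by Proposition \ref{flow}, and let $\psi_1,\dots,\psi_k\in\TT$. Set
\[
J_t:=\det\Big(\frac{V_t^i\cdot V_t^j}{\rho_t^2}\Big)_{i,j}\,\det(\nabla\psi_i\cdot\nabla\psi_j)_{i,j}.
\]
Then $J_t\rightsquigarrow J$ for some $J\in\Lp^\infty(\mu)$, and $\Det(T,\psi)\ll\mu\mres\{J>0\}$.
\end{prop}
\begin{proof}
By Lemma \ref{norms} and polarization, the two Gram matrices converge in the sense of $\rightsquigarrow$ to symmetric non negative matrices $A$ and $B$ respectively. Hence $J_t\rightsquigarrow J:=\det A\det B$.

Let $P:=(T_i\psi_j)_{i,j}$. For $\xi,\eta\in\RR^k$ put $V^\xi_t:=\sum_i\xi_iV_t^i$ and $\psi^\eta:=\sum_j\eta_j\psi_j$. By \eqref{flow2}, for every bounded Lipschitz $g$,
\[
\Big|\int g\ \xi\cdot P\eta\dd\mu\Big|\le\lim_{t\searrow0}\int|g|\,\frac{|V^\xi_t|}{\rho_t}\,|\nabla\psi^\eta|\,\rho_t\dd\mass=\int|g|\sqrt{(\xi\cdot A\xi)(\eta\cdot B\eta)}\dd\mu.
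\]
Therefore, at $\mu$-a.e.\ point, $(\xi\cdot P\eta)^2\le(\xi\cdot A\xi)(\eta\cdot B\eta)$ for all rational $\xi,\eta$, and so for all $\xi,\eta$. Where $P$ is invertible, this forces $A$ and $B$ to be positive definite.
\end{proof}

\section{The theory in finite dimension}
From now on $n:=\dim\XX$ is finite.

\subsection{A non concentration estimate}
Let $\mu$ and $\rho_t$ be as in the previous section, let $V^1_t,\dots,V^n_t$ satisfy \eqref{flow1}, and let $\psi_1,\dots,\psi_n\in\TT$. We set
\[
u_t:=1+\rho_t,\qquad U^i_t:=\frac{V^i_t}{u_t},\qquad M_t:=(U^i_t\cdot\nabla\psi_j)_{i,j}.
\]
Fix a smooth $\beta:\RR\to[0,1]$ with $\beta=0$ on $(-\infty,2]$ and $\beta=1$ on $[3,\infty)$. Fix also a smooth $\chi:\RR^{n\times n}\to[0,1]$ whose support is a compact set of invertible matrices. For $R\ge1$ define
\[
F_R(t):=\int u_t\,\beta(u_t/R)\,\chi(M_t)\dd\mass.
\]
This quantity measures the mass that lies where the density is large and the vector fields are quantitatively independent.

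\begin{prop}\label{key}
There is a bounded non decreasing function $\Psi:(0,1]\to\RR$ such that
\begin{equation}\label{keyeq}
|F_R(\tau)-F_R(s)|\le\Psi(\tau)-\Psi(s)\qquad\text{for every }0<s<\tau\le1\text{ and }R\ge1.
\end{equation}
Consequently
\begin{equation}\label{equi}
\lim_{R\to\infty}\limsup_{t\searrow0}F_R(t)=0.
\end{equation}
\end{prop}
\begin{proof}
Constants in this proof depend only on $n,\kappa,\beta,\chi,\mu(\XX)$ and the functions $\psi_j$. The function $\Psi$ will be built from
\[
a(t):=\sum_i\int\frac{|V^i_t|^2}{u_t}\dd\mass,\qquad b(t):=\sum_j\int\rho_t|\nabla\psi_j|^2\dd\mass,
\]
both of which are bounded on $(0,1]$.

\textsc{Step 1}. We reduce to bounded solutions. Fix $s<\tau$ and consider any solutions $\rho_t=\heat_{t-s}\rho_s$ and $V^i_t=\hodge{t-s}V^i_s$ on $[s,\tau]$ such that
\begin{equation}\label{class}
\rho_s\in\Lp^2(\mass),\qquad\|\rho_s\|_{\Lp^1}\le\mu(\XX),\qquad|V^i_s|\le e^{\kappa s}\rho_s.
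\end{equation}
By \eqref{HSU} they satisfy $|V^i_t|\le e^\kappa\rho_t$. We claim that, for suitable constants $C_1,C_2$,
\begin{equation}\label{claim}
|F_R(\tau)-F_R(s)|\le C_1\big[b-a\big]_s^\tau+C_2\int_s^\tau\Big(1+\sum_i\int\frac{|\dive V^i_t|^2}{u_t}\dd\mass\Big)\dd t.
\end{equation}

The integrands defining $a$ and $F_R$ are functions of $(\rho,V)$ with bounded second derivatives on the convex set $\{|V^i|\le e^\kappa\rho\}$, and they vanish at the origin together with their first derivatives. Also, $b$ is a continuous linear functional of $\rho\in\Lp^2(\mass)$. So $a$, $b$ and $F_R$ are continuous under $\Lp^2$ convergence of $(\rho,V)$. Along a solution they are continuous on $[s,\tau]$ and of class $C^1$ on $(s,\tau]$, with derivatives given by the chain rule.

Now multiply $\rho_s$ and $V^i_s$ by $\one_{\{\rho_s\le l\}}$. The corresponding solutions $\rho^l_t,V^{i,l}_t$ are bounded and satisfy \eqref{class}. As $l\to\infty$ they converge to $\rho_t,V_t^i$ in $\Lp^2$, with $\rho^l_t\nearrow\rho_t$. The energy inequality for $\hodge t$ gives
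\[
\int_s^\tau\|\dive(V^{i,l}_t-V^i_t)\|^2_{\Lp^2}\dd t\le\tfrac12\|V^{i,l}_s-V^i_s\|^2_{\Lp^2}\to0.
\]
Since $1+\rho^l_t\ge1$, every term of \eqref{claim} passes to the limit.

It is therefore enough to prove \eqref{claim} for bounded solutions, which we do in Steps 2--4. We fix $t\in(s,\tau)$ and drop it from the notation. Then $u,1/u\in\Alg$ and $V^i,U^i\in\Hb$, and the entries of $M$ are in $\HS\cap\Lp^\infty(\mass)$. By \eqref{leib},
\begin{equation}\label{VU}
\nabla V^i=u\nabla U^i+\nabla u\otimes U^i,\qquad\dive V^i=u\dive U^i+U^i\cdot\nabla u.
\end{equation}

\textsc{Step 2}. We estimate the dissipation
\[
D:=\sum_i\Big(\int u|\nabla U^i|^2\dd\mass+\Rc(uU^i,U^i)\Big)+\sum_j\Big(\int u|\Hess\psi_j|^2\dd\mass+\Rc(u\nabla\psi_j,\nabla\psi_j)\Big),
\]
all of whose terms are non negative. From the two heat equations,
\[
a'=\sum_i\Big(-2\EE(U^i,V^i)+\int\nabla|U^i|^2\cdot\nabla u\dd\mass\Big).
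\]
By \eqref{VU} and \eqref{leib}, $2\nabla U^i:\nabla V^i=2u|\nabla U^i|^2+\nabla|U^i|^2\cdot\nabla u$. The definition of $\Rc$ then gives
\[
a'=-2\sum_i\Big(\int u|\nabla U^i|^2\dd\mass+\Rc(uU^i,U^i)\Big)+2\kappa a.
\]
Similarly $b'=-\sum_j\int\nabla|\nabla\psi_j|^2\cdot\nabla u\dd\mass$. Since $\mathrm{d}\nabla\psi_j=0$, we have
\[
\EE(u\nabla\psi_j,\nabla\psi_j)=-\int u\,\nabla\psi_j\cdot\nabla\Delta\psi_j\dd\mass,
\]
while $2\nabla(u\nabla\psi_j):\Hess\psi_j=2u|\Hess\psi_j|^2+\nabla|\nabla\psi_j|^2\cdot\nabla u$. Hence
\[
\sum_j\Big(\int u|\Hess\psi_j|^2\dd\mass+\Rc(u\nabla\psi_j,\nabla\psi_j)\Big)=\frac{b'}2+\sum_j\int u\big(\kappa|\nabla\psi_j|^2-\nabla\psi_j\cdot\nabla\Delta\psi_j\big)\dd\mass.
\]
In the last integral $u=1+\rho$ multiplies a fixed function in $\Lp^1(\mass)\cap\Lp^\infty(\mass)$. We conclude that
\begin{equation}\label{diss}
D\le\tfrac12(b-a)'+C.
\end{equation}

\textsc{Step 3}. We bound $\nabla u$ on the set $G:=\{u\ge2\}\cap\{M\in\supp\chi\}$. This is the only step that uses the dimension. Put $\Theta:=1+\sum_i|\nabla U^i|+\sum_j|\Hess\psi_j|$. We show that
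\begin{equation}\label{grad}
\frac{|\nabla u|}u\le C\Big(\Theta+\sum_i\frac{|\dive V^i|}u\Big)\qquad\mass\text{-a.e.\ on }G.
\end{equation}
Let $\Gamma$ and $\Gamma'$ be the Gram matrices of $(\nabla\psi_j)_j$ and $(U^i)_i$. Since the tangent module has dimension at most $n$, we have $(\det M)^2=\det\Gamma\det\Gamma'$. Both Gram matrices are bounded by a constant, so
\begin{equation}\label{bases}
\det\Gamma\ge1/C\quad\text{and}\quad\det\Gamma'\ge1/C\qquad\text{on }G.
\end{equation}
On an $\RCD(K,\infty)$ space the divergence is not controlled pointwise by the covariant derivative. To estimate $\dive U^i$ we use instead the identity
\begin{equation}\label{cramer}
(\det\Gamma)\,U^i=\sum_l(M\adj\Gamma)_{il}\,\nabla\psi_l\qquad\mass\text{-a.e.\ on }\XX,
\end{equation}
where $\adj\Gamma$ is the adjugate matrix. On $\{\det\Gamma>0\}$ the fields $\nabla\psi_l$ form a basis and \eqref{cramer} is Cramer's rule. On $\{\det\Gamma=0\}$ both sides vanish, because $|\sum_l(\adj\Gamma)_{jl}\nabla\psi_l|^2=(\adj\Gamma)_{jj}\det\Gamma$.

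The coefficients in \eqref{cramer} belong to $\Alg$, they are bounded by $C$, and by \eqref{leib} their gradients are bounded by $C\Theta$. Taking the divergence and recalling that $\Delta\psi_l$ is bounded, we get $(\det\Gamma)|\dive U^i|\le C\Theta$. By \eqref{bases} and \eqref{VU},
\[
|U^i\cdot\nabla u|\le|\dive V^i|+Cu\Theta\qquad\text{on }G.
\]
By \eqref{bases} again, the fields $U^i$ form a basis on $G$ and $|\nabla u|\le C\sum_i|U^i\cdot\nabla u|$ there. This proves \eqref{grad}.

\textsc{Step 4}. We differentiate $F_R$. Its integrand is $\Phi(u,Z):=u\beta(u/R)\chi(Z/u)$, evaluated at $Z=(V^i\cdot\nabla\psi_j)_{i,j}=uM$. The partial derivatives are
\begin{align*}
f&:=\partial_u\Phi=\beta(u/R)\big(\chi(M)-M:\nabla\chi(M)\big)+(u/R)\beta'(u/R)\chi(M),\\
f_{ij}&:=\partial_{Z_{ij}}\Phi=\beta(u/R)\,\partial_{ij}\chi(M).
\end{align*}
As functions of $(\log u,M)$, they and their first derivatives are bounded independently of $R$, and they vanish unless $u\ge2$ and $M\in\supp\chi$. Thus $f,f_{ij}\in\HS\cap\Lp^\infty(\mass)$ and $X^i:=\sum_jf_{ij}\nabla\psi_j\in\Hb$. By the chain rule, \eqref{leib} and \eqref{VU},
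\[
|\nabla f|+|X^i|+|\nabla X^i|\le C\Big(\frac{|\nabla u|}u+\Theta\Big)\one_G,\qquad|V^i|+|\nabla V^i|\le Cu\Big(\frac{|\nabla u|}u+\Theta\Big).
\]
The two heat equations give
\begin{align*}
F_R'&=-\int\nabla f\cdot\nabla u\dd\mass-\sum_i\EE(X^i,V^i)\\
&=-\int\nabla f\cdot\nabla u\dd\mass-\sum_i\int\big(\nabla X^i:\nabla V^i-\kappa X^i\cdot V^i\big)\dd\mass-\sum_{i,j}\Rc(f_{ij}\nabla\psi_j,uU^i).
\end{align*}
By \eqref{CS}, the last sum is at most $CD$ in absolute value. Using \eqref{grad} and the inequality $u\le2\rho$ on $G$, we obtain
\[
|F_R'|\le CD+C\int_Gu\Big(\frac{|\nabla u|}u+\Theta\Big)^2\dd\mass\le C\Big(1+D+\sum_i\int\frac{|\dive V^i|^2}u\dd\mass\Big).
\]
Inserting \eqref{diss} and integrating in time proves \eqref{claim}.

\textsc{Step 5}. We return to the original solutions. By \eqref{flow1}, $\int|\dive V^i_t|^2/u_t\dd\mass\le\mu(\XX)$. So \eqref{claim} gives \eqref{keyeq} with
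\[
\Psi(t):=C_1(b(t)-a(t))+C_2(1+n\mu(\XX))\,t.
\]
This function is bounded, and it is non decreasing by \eqref{keyeq} itself. For fixed $\tau$ we have $F_R(\tau)\le2\int_{\{u_\tau\ge2R\}}\rho_\tau\dd\mass\to0$ as $R\to\infty$. Hence
\[
\limsup_{R\to\infty}\limsup_{s\searrow0}F_R(s)\le\Psi(\tau)-\lim_{s\searrow0}\Psi(s),
\]
and \eqref{equi} follows by letting $\tau\searrow0$.
\end{proof}

\subsection{Absolute continuity}
\begin{prop}\label{det}
Let $T_1,\dots,T_k$ be $1$-currents and let $\psi_1,\dots,\psi_k\in\TT$. If $k>n$, then $\Det(T,\psi)=0$. If $k=n$, then $\Det(T,\psi)\ll\mass\mres\XX_n$.
\end{prop}
\begin{proof}
\textsc{Step 1}. We reduce to normal currents with bounded support. Suppose that $T^l_i\to T_i$ in mass. With respect to a common dominating measure, $T_i^l\psi_j\to T_i\psi_j$ in $\Lp^1$. Since $|\det|^{1/k}$ is continuous with linear growth, $\Det(T^l,\psi)\to\Det(T,\psi)$ in total variation. Both conclusions are stable under this convergence, so the reduction follows from Theorem \ref{approx}.

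Put $\mu:=\sum_i(\|T_i\|+|\partial T_i|)$ and let $V^i_t,J_t,J$ be as in Proposition \ref{gram}. If $k>n$, then $J_t=0$, so $J=0$ and $\Det(T,\psi)=0$.

\textsc{Step 2}. Let $k=n$. Fix $\epsilon>0$ and a continuous $\theta:\RR\to[0,1]$ with $\theta=0$ on $(-\infty,\epsilon]$ and $\theta=1$ on $[2\epsilon,\infty)$. By Proposition \ref{gram}, it suffices to prove that $\theta(J)\mu\ll\mass\mres\XX_n$.

We have $J_t=0$ outside $\XX_n$, and $(\det M_t)^2=(\rho_t/u_t)^{2n}J_t$. On $\{\rho_t\ge1\}\cap\{J_t\ge\epsilon\}$ the matrix $M_t$ therefore lies in the compact set
\[
\big\{M:\ |\det M|\ge2^{-n}\sqrt\epsilon,\ \ |M_{ij}|\le e^\kappa\Lip(\psi_j)\text{ for all }i,j\big\}.
\]
Choose $\chi$ equal to $1$ on this set. Then, for every $R\ge1$,
\[
\int_{\{\rho_t\ge3R\}}\theta(J_t)\rho_t\dd\mass\le F_R(t).
\]
Let $E$ be a compact set with $\mass(E\cap\XX_n)=0$, and let $g_\delta:=(1-\dist(\cdot,E)/\delta)^+$. Since $\theta(J_t)\rightsquigarrow\theta(J)$,
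\[
\int_E\theta(J)\dd\mu\le\lim_{t\searrow0}\int g_\delta\,\theta(J_t)\rho_t\dd\mass\le3R\int_{\XX_n}g_\delta\dd\mass+\limsup_{t\searrow0}F_R(t).
\]
Let first $\delta\searrow0$ and then $R\to\infty$. By \eqref{equi} we get $\int_E\theta(J)\dd\mu=0$, and we conclude by inner regularity.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,\infty)$ space with $n:=\dim\XX<\infty$, and let $\nu$ be a nonzero finite Borel measure on $\XX$. Then:
\begin{enumerate}[label=\roman*)]
\item $\nu$ does not carry $n+1$ independent $1$-currents;
\item $\nu$ carries $n$ independent $1$-currents if and only if $\nu\ll\mass\mres\XX_n$.
\end{enumerate}
In particular, on an $\RCD(K,N)$ space of essential dimension $n$, the measure $\nu$ carries $n$ independent $1$-currents if and only if $\nu\ll\mass$.
\end{thm}
\begin{proof}
\textsc{Step 1}. We show that independence is detected by test functions. Let $T_1,\dots,T_k$ be as in Definition \ref{indep} and put $\mu:=\nu+\sum_i\|T_i\|$. For $\psi\in\TT$ consider $v_\psi:=(T_i\psi)_i\in\Lp^1(\mu;\RR^k)$. By separability there is a countable $\TT_0\subseteq\TT$ such that $\{v_\psi\}_{\psi\in\TT_0}$ is dense in $\{v_\psi\}_{\psi\in\TT}$. Fix Borel representatives, and let $\Omega$ be the set of points $x$ at which $\{v_\psi(x)\}_{\psi\in\TT_0}$ spans $\RR^k$.

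The Gram--Schmidt procedure gives a Borel map $a:\XX\to\RR^k$ that vanishes on $\Omega$ and, outside $\Omega$, is a unit vector orthogonal to $v_\psi$ for all $\psi\in\TT_0$. The current $S:=\sum_iT_i\mres a_i$ satisfies $S(g,\psi)=\int g\,a\cdot v_\psi\dd\mu=0$ for $\psi\in\TT_0$, and hence for $\psi\in\TT$. By the continuity of currents the same holds for Lipschitz functions with bounded support, and then for all Lipschitz functions. So $S=0$, and independence gives $\nu(\XX\setminus\Omega)=0$.

It follows that $\nu$ vanishes on any Borel set that is negligible for all of the countably many measures $\Det(T,\psi)$, $\psi\in\TT_0^k$. Proposition \ref{det} now gives i) and the ``only if'' part of ii).

\textsc{Step 2}. We prove the converse. Let $\psi_1,\dots,\psi_k\in\TT$ and let $B$ be a bounded Borel set on which their gradients are linearly independent. Define
\[
T_i(g,f):=\int_Bg\,\nabla\psi_i\cdot\nabla f\dd\mass.
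\]
These are $1$-currents: if $f_l\to f$ pointwise with bounded Lipschitz constants, then $\nabla f_l\to\nabla f$ weakly in $\Lp^2$ on $B$, by the closedness of the gradient. Testing with $f=\psi_j$ shows that they are independent for $\mass\mres B$. Gradients of functions in $\TT$ generate the tangent module, so countably many disjoint sets $B$ of this kind cover almost all of $\bigcup_{l\ge k}\XX_l$. By the observations after Definition \ref{indep}, every finite measure that is absolutely continuous with respect to $\mass\mres\bigcup_{l\ge k}\XX_l$ carries $k$ independent $1$-currents. The case $k=n$ completes the proof. This step does not use that $\dim\XX$ is finite.
\end{proof}

\subsection{Differentiability, currents and rigidity of the measure}
Following \cite{Che99}, a \emph{$k$-dimensional chart} for a measure $\nu$ consists of a Borel set $U$ with $\nu(U)>0$ and a Lipschitz map $\varphi:\XX\to\RR^k$ with the following property. For every Lipschitz $f:\XX\to\RR$ and $\nu$-a.e.\ $x\in U$ there is a unique $\mathrm{d}f(x)\in\RR^k$ such that
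\[
f(y)=f(x)+\mathrm{d}f(x)\cdot(\varphi(y)-\varphi(x))+o(\dist(x,y))\qquad\text{as }y\to x.
\]

\begin{cor}[Converse of Rademacher's theorem]\label{rad}
Let $(U,\varphi)$ be a $k$-dimensional chart for a finite Borel measure $\nu$ on $\XX$. Then $k\le n$, and if $k=n$ then $\nu\mres U\ll\mass$.
\end{cor}
\begin{proof}
The space $(\XX,\dist,\nu\mres U)$ is a Lipschitz differentiability space. By \cite[Theorem 6.6]{Bat15}, $U$ splits into countably many Borel sets $B$ such that $\nu\mres B$ has $k$ Alberti representations in the $\varphi$-directions of independent cones $\mathcal C_1,\dots,\mathcal C_k\subseteq\RR^k$. Here independence means that any nonzero vectors $w_i\in\mathcal C_i$ are linearly independent.

By \cite{Sch16a,Sch16b}, averaging the derivative along the curves of the $i$-th representation defines a $1$-current $T_i$ with $\|T_i\|\ll\nu\mres B$ and $(T_i\varphi_j)_j\in\mathcal C_i\setminus\{0\}$ $\nu$-a.e.\ on $B$. Hence $\det(T_i\varphi_j)\ne0$ $\nu$-a.e.\ on $B$. It follows that $\nu\mres U$ carries $k$ independent $1$-currents, and Theorem \ref{main} applies.
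\end{proof}

\begin{cor}\label{curr}
Let $T$ be a metric $k$-current on $\XX$. If $k>n$, then $T=0$. If $k=n$, then $\|T\|\ll\mass\mres\XX_n$.
\end{cor}
\begin{proof}
Fix Lipschitz functions $f_1,\dots,f_k$ and let $\sigma$ be the signed measure $g\mapsto T(g,f_1,\dots,f_k)$. Let $T_i(g,f)$ be the $1$-current obtained by putting $f$ in place of $f_i$ in this expression. By the alternating property \cite[Theorem 3.5]{AK00}, $T_i(g,f_j)=\delta_{ij}\int g\dd\sigma$. Thus $|\sigma|$ carries $k$ independent $1$-currents, and we can apply Theorem \ref{main} to it. This is enough, because a Borel set that is negligible for all such measures $|\sigma|$ is $\|T\|$-negligible \cite[Proposition 2.7]{AK00}.
\end{proof}

\begin{cor}\label{bilip}
The following hold.
\begin{enumerate}[label=\roman*)]
\item Let $E\subseteq\XX$ be a Borel set with $\mass(E)=0$. Then $\mathcal H^n(E\cap F(A))=0$ for every Borel $A\subseteq\RR^n$ and every Lipschitz $F:A\to\XX$.
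\item Let $(\XX',\dist',\mass')$ be an $\RCD(K',\infty)$ space and $F:\XX'\to\XX$ a bi-Lipschitz homeomorphism. Then $\dim\XX'=n$, and $F_*(\mass'\mres\XX'_n)$ and $\mass\mres\XX_n$ are mutually absolutely continuous.
\end{enumerate}
In particular, bi-Lipschitz homeomorphisms between $\RCD(K,N)$ spaces with $N<\infty$ preserve negligible sets.
\end{cor}
\begin{proof}
For i), by \cite{Kir94} we can assume that $A$ is compact and $F$ is bi-Lipschitz. Consider the $1$-currents $T_i(g,f):=\int_Ag\circ F\ \partial_i(f\circ F)\dd\mathcal L^n$, where $f\circ F$ is extended to a Lipschitz function on $\RR^n$. Testing with Lipschitz extensions of the components of $F^{-1}$ shows that they are independent for $F_*(\mathcal L^n\mres A)$. This measure is equivalent to $\mathcal H^n\mres F(A)$, so the latter is absolutely continuous with respect to $\mass$ by Theorem \ref{main}.

For ii), the property in Definition \ref{indep} is invariant under bi-Lipschitz homeomorphisms. Step 2 of the proof of Theorem \ref{main}, applied on $\XX'$, together with item i) of that theorem, applied on $\XX$, gives $\dim\XX'\le n$. Exchanging the two spaces gives equality. The statement on the measures then follows from item ii) of Theorem \ref{main}.
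\end{proof}

\begin{rem}\label{gauss}
When $\dim\XX=\infty$, the class of $\mass$ has no characterization in terms of the distance. Indeed, let $\gamma$ be a centred non degenerate Gaussian measure on an infinite dimensional separable Hilbert space, and let $\gamma'$ be its image under $x\mapsto2x$. Both measures are log-concave with full support, so both make the Hilbert space an $\RCD(0,\infty)$ space. By the Feldman--H\'ajek theorem they are mutually singular.
\end{rem}

\end{document}
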